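# Student's t bounds the robust t-statistic: finite-sample validity of Welch, Eicker–White and cluster-robust tests

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a studentized linear statistic has tails no heavier than Student's, whatever the variances of the observations, when the degrees of freedom are read off from one eigenvalue of the variance estimator. The errors may be arbitrary Gaussian scale mixtures. The bound holds for all sample sizes and at every two-sided level $\alpha\le P(|Z|>\sqrt3)=0.0832\ldots$, and this range is optimal. It gives sharp confidence intervals for the $k$-sample Behrens–Fisher problem in which every observation has its own variance. It also gives a closed-form critical value, $t_{1/h-1}/\sqrt{1-h}$, that controls the exact size of heteroskedasticity-robust and cluster-robust $t$-tests in linear regression. Here $h$ is a weighted leverage, which cannot be replaced by ordinary leverage. The proof rests on a trace inequality and a convexity property of Student quantiles.

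## 1. Introduction

Zholud [16], following Bradley and Hotelling, studied the one-sample, two-sample and Welch $t$-statistics for a small sample with joint density $g$. He showed that their tail probabilities are asymptotically $K_g$ times a Student tail as the threshold tends to infinity. His aim was to obtain reliable small $p$-values from few observations that are non-normal and non-homogeneous.

The constant $K_g$ depends on the unknown law, and it is unbounded even for normal data. For Welch's statistic with two samples of size two it equals $(k^2+1)/(2k)$, where $k$ is the unknown ratio of standard deviations. So the practical question remains: is there an explicit tail bound that holds without knowing the variances? The same question arises for the robust $t$-statistics of linear regression [10, 15], of which Welch's statistic is a special case.

### Previous results

- **Constant variance within each normal sample.** Welch's statistic is dominated by Student's law with $\min n_j-1$ degrees of freedom (Hsu; Mickey and Brown [11]). Banerjee [5] obtained a shorter interval by using a separate quantile for each sample.
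- **One sample, arbitrary variances.** Bakirov and Székely [4] proved that the usual $t$-test is valid for Gaussian scale mixtures at levels up to $0.083$. This is the basis of the sample-splitting method of Ibragimov and Müller [8].
- **Two samples, arbitrary variances.** Ibragimov and Müller [9] established validity with $\min n_j-1$ degrees of freedom for sample sizes at most 50 and a finite grid of levels. They combined a reduction of Bakirov [3] with numerical computation.
- **Regression.** Pötscher and Preinerstorfer [12, 13] characterized when a finite size-controlling critical value exists, and compute it by numerical optimization over the variances. They also show that the usual degrees-of-freedom corrections can over-reject substantially. Hansen [7] proved an explicit general bound: the jackknife $t$-ratio is dominated by the Cauchy law. That bound gives a 5% critical value of $12.71$, however large the sample.

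### What is new

Theorem 1 is a single inequality for quadratic variance estimators. It contains the one-sample theorem of Bakirov and Székely and has two main consequences.

Theorem 2 settles the Behrens–Fisher size problem under arbitrary variances for any number of samples, all sample sizes and all levels up to $0.083$. For unequal sample sizes its intervals are shorter than those of [9].

Theorem 3 gives what is, to my knowledge, the first closed-form critical value for the ordinary robust $t$-statistic in general regression that is valid in finite samples and tends to the normal quantile in regular designs.

## 2. Results

For real $\nu>0$, let $t_\nu=t_{\nu,\alpha}$ be the two-sided level-$\alpha$ critical value of Student's law with $\nu$ degrees of freedom. Let $z$ be the corresponding normal critical value. Put
$$\alpha_0=P(|N(0,1)|>\sqrt3)=0.0832\ldots,$$
so that $\alpha\le\alpha_0$ means $z^2\ge3$. We write $\preceq$ for the positive semidefinite order.

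The coordinates of $\mathbb R^n$ are partitioned into $G$ clusters. The unclustered case has $G=n$. For a matrix $M$, let $M^\circ$ be its block-diagonal part, with blocks $M_{gg}$.

**Error model.** We assume $\varepsilon=\Sigma^{1/2}Z$. Here $Z$ is standard normal in $\mathbb R^n$, and $\Sigma=\Sigma^\circ\succeq0$ is unknown, possibly random, and independent of $Z$.

The model allows arbitrary variances, arbitrary covariances within clusters, and dependent random scales. It includes independent Student, Laplace, logistic and symmetric stable errors, with a different law for each observation. No moments are assumed. All our rejection regions are open, so by Fatou's lemma excluding singular $\Sigma$ would not change any worst-case rejection probability.

Consider a linear statistic $w^\top\varepsilon$ with variance estimator $\varepsilon^\top V\varepsilon$, where $V\succeq0$. We use two conditions:
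$$\text{(A)}\quad (ww^\top)^\circ\preceq V^\circ,\qquad\qquad \text{(B)}\quad V\preceq\Big(1+\frac1\nu\Big)V^\circ .$$
Condition (A) says exactly that the variance estimator is not biased downward for any fixed $\Sigma$. Condition (B) says that $V$, normalized to a (block) correlation matrix, has largest eigenvalue at most $1+1/\nu$.

**Theorem 1.** *Let $0<\alpha\le\alpha_0$ and $\nu>0$. If (A) and (B) hold, then for every error law in the model*
$$P\Big(|w^\top\varepsilon|>t_\nu\sqrt{\varepsilon^\top V\varepsilon}\Big)\le\alpha. \tag{1}$$
*More generally, group the clusters into $k$ disjoint samples, so that $\varepsilon=(\varepsilon_1,\dots,\varepsilon_k)$. If each triple $(w_j,V_j,\nu_j)$ satisfies (A) and (B), then*
$$P\Big(\Big(\sum_{j=1}^k w_j^\top\varepsilon_j\Big)^2>\sum_{j=1}^k t_{\nu_j}^2\,\varepsilon_j^\top V_j\varepsilon_j\Big)\le\alpha. \tag{2}$$
*The theorem is false for every $\alpha\in(\alpha_0,1)$.*

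The degrees of freedom do not depend on $\alpha$. The resulting Student $p$-values are therefore valid at arbitrarily small levels, as multiple testing requires.

**Theorem 2 (Behrens–Fisher).** *Let $Y_{ji}=\mu_j+\varepsilon_{ji}$ for $1\le j\le k$ and $1\le i\le n_j$, with $n_j\ge2$ and errors in the unclustered model. Let $\bar Y_j$ and $S_j^2$ be the sample means and variances, and let $c_1,\dots,c_k$ be nonzero. For $\alpha\le\alpha_0$, the interval*
$$\sum_j c_j\bar Y_j\ \pm\ \Big(\sum_j c_j^2\,t_{n_j-1}^2\,\frac{S_j^2}{n_j}\Big)^{1/2}$$
*for $\sum_jc_j\mu_j$ has worst-case coverage exactly $1-\alpha$. No multiplier $t_{n_j-1}$ can be decreased, even if the others are increased. In particular, Welch's statistic with $\min_jn_j-1$ degrees of freedom has size exactly $\alpha$.*

Next let $Y=X\beta+\varepsilon$, where $X$ is a fixed $n\times p$ matrix of rank $p$. Let $\hat\beta$ and $\hat e$ be the least-squares estimator and residuals. For $c\ne0$ put $w=X(X^\top X)^{-1}c$. The usual robust variance estimate of $c^\top\hat\beta$ is
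$$\mathrm{se}^2=\sum_{g=1}^G(w_g^\top\hat e_g)^2 ,$$
where the subscript $g$ selects the rows of cluster $g$. This is the Liang–Zeger estimator, and White's HC0 in the unclustered case.

Let $\tilde X$ be the $G\times p$ matrix with rows $w_g^\top X_g$, and let $\tilde H$ be the orthogonal projection onto its column space. Define the **score leverage**
$$h=\max_g\tilde H_{gg}.$$
It depends only on $X$, $c$ and the clusters. It is positive because the rows of $\tilde X$ sum to $c^\top$.

**Theorem 3 (regression).** *If $h<1$ and $\alpha\le\alpha_0$, then for every error law in the model*
$$P\Big(|c^\top(\hat\beta-\beta)|>\frac{t_{1/h-1}}{\sqrt{1-h}}\;\mathrm{se}\Big)\le\alpha. \tag{3}$$
*Whenever $1/h$ is an integer, equality holds for some design with score leverage $h$.*

In the unclustered case the bound also applies to the larger standard errors HC1–HC4. At the 5% level the critical values are as follows.

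| $h$ | 0.2 | 0.1 | 0.05 | 0.01 | $\to0$ |
|---|---|---|---|---|---|
| critical value | 3.10 | 2.38 | 2.15 | 1.99 | 1.96 |

By the expansion (9) below, the critical value is $z\{1+(z^2+3)h/4+O(h^2)\}$. So the guarantee costs nothing asymptotically when $h\to0$.

For example, suppose the data are unclustered, the rows $x_i^\top$ are i.i.d. with finite fourth moments, and the error model holds given $X$. Assume that $E[xx^\top]$ and $E[(x^\top b)^2xx^\top]$ are nonsingular, where $b=E[xx^\top]^{-1}c$. The rows of $n\tilde X$ are $(x_i^\top b_n)x_i^\top$ with $b_n\to b$. The strong law and $\max_{i\le n}|x_i|^4/n\to0$ then give $h\to0$ almost surely.

Sections 3–5 prove Theorem 1. The starting point, an integral formula for a Gaussian quadratic form with one positive eigenvalue, follows Bakirov and Székely. Their subsequent optimization over the variances is replaced here by Lemmas 4 and 7.

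## 3. A convexity property of Student quantiles

Let $\zeta=1/\sin^2U$, with $U$ uniform on $(0,\pi/2)$. Its density is $1/(\pi x\sqrt{x-1})$ on $(1,\infty)$. Craig's formula [6] states that
$$P(N(0,1)^2>s)=E\,e^{-\zeta s/2},\qquad s\ge0. \tag{4}$$
Fix $\alpha\in(0,1)$ and define
$$y(\nu)=\nu/t_\nu^2 .$$
By (4) and the Laplace transform of $\chi^2_\nu$, this function is characterized by
$$E\,\big(1+\zeta/y(\nu)\big)^{-\nu/2}=\alpha. \tag{5}$$
The expectation $E(1+\zeta/y)^{-\nu/2}$ is smooth in $(\nu,y)$. It increases from 0 to 1 in $y$ and decreases from 1 to 0 in $\nu$, with nonzero partial derivatives. Hence $y$ is a smooth increasing bijection of $(0,\infty)$.

**Lemma 4.** *For every $\alpha\in(0,1)$, the function $y$ is strictly convex on $(0,\infty)$.*

A different property of the associated beta quantiles, log-concavity, was proved by Askitis [2].

*Proof.* Regard $y$ as a function of $a=\nu/2$, and put $\eta=ay'/y$.

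**Step 1: a formula for $y''$.** Let
$$S=\log(1+\zeta/y),\qquad \ell=\log(1+1/y),\qquad q=1-e^{-\ell}=\frac1{1+y}.$$
Equation (5) reads $Ee^{-aS}=\alpha$, and $\partial S/\partial y=-(1-e^{-S})/y$. Differentiating in $a$ gives
$$\eta=\frac{E[e^{-aS}S]}{E[e^{-aS}(1-e^{-S})]}.$$
The density of $S$ on $(\ell,\infty)$ is proportional to $(1-e^{-s})^{-1}(e^s-e^\ell)^{-1/2}$. Consequently
$$\eta=E\,\omega(\ell+L),\qquad \omega(s)=\frac{s}{1-e^{-s}},$$
where $L$ has density proportional to $e^{-(a+1/2)r}(1-e^{-r})^{-1/2}$ on $r>0$. Equivalently, $e^{-L}\sim\mathrm{Beta}(a+\frac12,\frac12)$.

Since $a\ell'=-\eta q$, a second differentiation gives
$$a\eta'=-\eta q\,E\omega'(\ell+L)-a\operatorname{Cov}(\omega(\ell+L),L).$$
Also $a^2y''/y=a\eta'+\eta^2-\eta$. Therefore
$$\frac{a^2y''}{y}=\eta\,E\big[\omega(\ell+L)-1-q\,\omega'(\ell+L)\big]-a\operatorname{Cov}(\omega(\ell+L),L). \tag{6}$$

**Step 2: the first term.** Write $\omega(s)=s/2+\chi(s)$, where
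$$\chi(s)=\frac s2\coth\frac s2=1+\sum_{j\ge1}\frac{2s^2}{s^2+4\pi^2j^2}.$$
For $s\ge0$, the function $2s^2/(s^2+d)$ is increasing, and its second derivative is $4d(d-3s^2)/(s^2+d)^3\le4/d$. Hence $\chi'\ge0$ and $\chi''\le\sum_j(\pi j)^{-2}=1/6$.

We have $\chi(0)=1$, $\chi'(0)=0$ and $(\chi-3\chi'^2)'=\chi'(1-6\chi'')\ge0$. It follows that
$$\chi'(s)\le s/6,\qquad \chi(s)-1\ge3\chi'(s)^2 .$$
Moreover $\ell=-\log(1-q)\ge q+q^2/2$. So at $s=\ell+L$,
$$\omega-1-q\omega'\ \ge\ \frac L2+\frac{\ell-q}2+3\chi'^2-q\chi'\ \ge\ \frac L2+\frac{q^2}4-\frac{q^2}{12}\ \ge\ \frac L2 .$$
Put $m=EL$. Since $\omega(s)\ge1+s/2$, the first term of (6) is at least
$$\Big(1+\frac{\ell+m}2\Big)\frac m2 . \tag{7}$$

**Step 3: the covariance.** Put $b=a+\frac14$ and $\theta=a/b\in(0,1)$. Let $k_j$ be the cumulants of $L$. Then $k_1=m=\psi(a+1)-\psi(a+\frac12)$, where $\psi$ is the digamma function, and $k_{j+1}=-\partial_ak_j$. The standard integral for $\psi$ gives
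$$k_j=\int_0^\infty\frac{u^{j-1}e^{-(a+1/2)u}}{1+e^{-u/2}}\,du=\int_0^\infty\frac{u^{j-1}e^{-bu}}{2\cosh(u/4)}\,du .$$
The first integral shows $m\ge1/(2a+1)$. As $2b^2\ge a(2a+1)$, this gives $mb\ge\theta/2$. In the second integral $1/\cosh(u/4)$ is decreasing, so integration by parts gives $bk_{j+1}\le jk_j$. Thus $k_2\le m/b$ and $k_3\le2m/b^2$.

Let $\Omega(s)=s/2+s^2/12$. By Step 2, $\Omega-\omega$ is nondecreasing, so $(\Omega-\omega)(\ell+L)$ has nonnegative covariance with $L$. Hence
$$a\operatorname{Cov}(\omega(\ell+L),L)\le a\Big[\Big(\frac12+\frac\ell6\Big)k_2+\frac{k_3+2mk_2}{12}\Big]\le\theta m\Big(\frac12+\frac{\ell+m}6+\frac1{6b}\Big). \tag{8}$$

**Step 4: conclusion.** Insert (7) and (8) into (6), and use $b(1-\theta)=\frac14$ and $(\ell+m)b\ge\theta/2$:
$$\frac bm\cdot\frac{a^2y''}y\ \ge\ \frac18-\frac\theta6+(\ell+m)\,b\Big(\frac14-\frac\theta6\Big)\ \ge\ \frac{(1-\theta)(3+2\theta)}{24}\ >0. \qquad\blacksquare$$

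The restriction on $\alpha$ enters only through the next lemma.

**Lemma 5.** *Let $\alpha\le\alpha_0$ and $\nu>0$. Let $N\mapsto\kappa N-\sigma$ be the tangent line to $y$ at $N=\nu$. Then*
$$\kappa>0,\qquad \sigma\ge0,\qquad \kappa-\frac\sigma\nu=\frac1{t_\nu^2},\qquad \kappa+\sigma\le1 .$$

*Proof.* We have $\kappa=y'(\nu)>0$ and $\sigma=\nu\kappa-y(\nu)$, which gives the identity. Convexity and $y(0+)=0$ give $\sigma\ge0$. Fisher's expansion [1, 26.7.5] is
$$t_N=z+\frac{z^3+z}{4N}+O(N^{-2}),\qquad N\to\infty. \tag{9}$$
It shows that the convex function $y(N)-N/z^2+(z^2+1)/(2z^2)$ tends to zero at infinity. This function is therefore nonincreasing and nonnegative. So $\kappa\le1/z^2$ and $\sigma\le(z^2+1)/(2z^2)$. Adding, $\kappa+\sigma\le(z^2+3)/(2z^2)\le1$. $\blacksquare$

Define $\gamma(x)=1/y^{-1}(1/x)$ for $x>0$, and $\gamma(0)=0$. By convexity, $y(N)\ge\kappa N-\sigma$ for all $N>0$. Taking $N=1/\gamma(x)$ shows that every tangent line gives a lower bound
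$$\gamma(x)\ge\frac{\kappa x}{1+\sigma x},\qquad x\ge0. \tag{10}$$

**Lemma 6.** *If finitely many numbers $x_i,m_i\ge0$ satisfy $\sum_im_i\gamma(x_i)\ge1$, then*
$$E\prod_i(1+\zeta x_i)^{-m_i/2}\le\alpha .$$

*Proof.* Discard the terms with $x_i=0$. Put $F_i=(1+\zeta x_i)^{-1/(2\gamma(x_i))}$. Then $0<F_i\le1$, and $EF_i=\alpha$ by (5). Let $e_i=m_i\gamma(x_i)$ and $e=\sum_i e_i\ge1$. The arithmetic–geometric mean inequality gives
$$\prod_i F_i^{e_i}\le\prod_i F_i^{e_i/e}\le\sum_i\frac{e_i}eF_i .$$
Take expectations. $\blacksquare$

## 4. A trace inequality

**Lemma 7.** *Let $\kappa>0$, $\sigma\ge0$ and $\kappa+\sigma\le1$, and put $\phi(x)=x/(1+\sigma x)$. Let $0\preceq A\preceq D$ be $d\times d$ matrices and let $u\in\mathbb R^d$. Set $v=(I+A)^{-1/2}u$. Suppose that $|v|\le1$ and*
$$\operatorname{tr}\Big[(I+\sigma D)^{-1}\big(uu^\top+\sigma D-(\kappa+\sigma)A\big)\Big]\le0. \tag{11}$$
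*Then*
$$\kappa\big[\operatorname{tr}\phi(A)-v^\top\phi(A)v\big]\ge|v|^2 .$$

*Proof.* Put
$$R=(I+\sigma A)^{-1},\qquad C=(I+\sigma D)^{-1},\qquad \Delta=R-C,\qquad r=u^\top Ru,\qquad \tau=\frac\kappa{1-\sigma}.$$
Then $0\preceq\Delta\preceq R$, $r\ge|v|^2$ and $0<\tau\le1$. The identity $R-(I+A)^{-1}=(1-\sigma)\phi(A)(I+A)^{-1}$ gives
$$\kappa\,v^\top\phi(A)v=\tau(r-|v|^2). \tag{12}$$

Let $M=I+(\kappa+\sigma)A-uu^\top$. By (11),
$$\operatorname{tr}(CM)\ge\operatorname{tr}[C(I+\sigma D)]=d.$$
A direct computation gives $\operatorname{tr}(RM)=d+\kappa\operatorname{tr}\phi(A)-r$. Subtracting,
$$\kappa\operatorname{tr}\phi(A)\ge r+\operatorname{tr}(\Delta M). \tag{13}$$

Now write $M$ as a convex combination:
$$M=\tau\,(I+A-uu^\top)+(1-\tau)\,(R^{-1}-uu^\top).$$
The first matrix is positive semidefinite because $|v|\le1$, so its trace against $\Delta$ is nonnegative.

For the second, put $\tilde\Delta=R^{-1/2}\Delta R^{-1/2}$ and $\tilde u=R^{1/2}u$. Then $0\preceq\tilde\Delta\preceq I$, and $I-\tilde u\tilde u^\top$ has eigenvalues $1,\dots,1,1-r$. Hence
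$$\operatorname{tr}[\Delta(R^{-1}-uu^\top)]=\operatorname{tr}[\tilde\Delta(I-\tilde u\tilde u^\top)]\ge\min(0,1-r)\ge|v|^2-r .$$
So (13) yields
$$\kappa\operatorname{tr}\phi(A)\ge r-(1-\tau)(r-|v|^2)=|v|^2+\tau(r-|v|^2).$$
Subtract (12). $\blacksquare$

## 5. Proof of Theorem 1

It suffices to prove (2). By conditioning we may assume that $\Sigma=\bigoplus_j\Sigma_j$ is deterministic. Define
$$u_j=\Sigma_j^{1/2}w_j,\qquad A_j=t_{\nu_j}^2\,\Sigma_j^{1/2}V_j\Sigma_j^{1/2},\qquad D_j=\Big(1+\frac1{\nu_j}\Big)t_{\nu_j}^2\,\Sigma_j^{1/2}V_j^\circ\Sigma_j^{1/2}.$$
Let $u=(u_1,\dots,u_k)$, $A=\bigoplus_jA_j$ and $Q=uu^\top-A$. The event in (2) is $\{Z^\top QZ>0\}$.

**Step 1: normalization.** The form $Q$ is nonpositive on $u^\perp$, so it has at most one positive eigenvalue. If it has none, the event is empty. Otherwise rescale $\Sigma$, which does not change the event, so that the eigenvalues of $Q$ are $1,-\lambda_1,\dots,-\lambda_{n-1}$ with all $\lambda_i\ge0$.

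Put $v=(I+A)^{-1/2}u$, with blocks $v_j=(I+A_j)^{-1/2}u_j$. The matrix
$$I-Q=(I+A)^{1/2}(I-vv^\top)(I+A)^{1/2}$$
is singular. Hence
$$\sum_j|v_j|^2=|v|^2=1. \tag{14}$$

**Step 2: a determinant bound.** Diagonalizing $Q$ and using (4),
$$P(Z^\top QZ>0)=E\prod_{i=1}^{n-1}(1+\zeta\lambda_i)^{-1/2}.$$
For $s>1$, the rank-one determinant formula and (14) give
$$\begin{aligned}
(1-s)\prod_{i=1}^{n-1}(1+s\lambda_i)=\det(I-sQ)&=\det(I+sA)\,\big[1-s\,v^\top(I+A)(I+sA)^{-1}v\big]\\
&=(1-s)\det(I+sA)\;v^\top(I+sA)^{-1}v .
\end{aligned}$$
Let $x_1,\dots,x_n$ be the eigenvalues of $A$. Let $p_1,\dots,p_n$ be the squared coordinates of $v$ in a corresponding orthonormal eigenbasis, so that $\sum_i p_i=1$. By the arithmetic–geometric mean inequality,
$$\prod_{i=1}^{n-1}(1+s\lambda_i)=\prod_{i=1}^n(1+sx_i)\sum_{i=1}^n\frac{p_i}{1+sx_i}\ \ge\ \prod_{i=1}^n(1+sx_i)^{1-p_i}.$$
By Lemma 6 with $m_i=1-p_i$, it remains to show that
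$$\sum_{i=1}^n(1-p_i)\gamma(x_i)=\sum_{j=1}^k\operatorname{tr}\big[\gamma(A_j)(I-v_jv_j^\top)\big]\ge1. \tag{15}$$

**Step 3: the contribution of one sample.** Fix $j$, and take $(\kappa,\sigma)$ from Lemma 5 with $\nu=\nu_j$. Condition (B) gives $0\preceq A_j\preceq D_j$, and (14) gives $|v_j|\le1$.

For $(A_j,D_j,u_j)$, the left side of (11) equals $\operatorname{tr}(WF)$, where
$$W=\Sigma_j^{1/2}(I+\sigma D_j)^{-1}\Sigma_j^{1/2},\qquad F=w_jw_j^\top+t_{\nu_j}^2\Big[\sigma\Big(1+\frac1{\nu_j}\Big)V_j^\circ-(\kappa+\sigma)V_j\Big].$$
The matrix $W$ is positive semidefinite and block diagonal over the clusters, so $\operatorname{tr}(WF)=\operatorname{tr}(WF^\circ)$. By Lemma 5 and (A),
$$F^\circ=(w_jw_j^\top)^\circ-t_{\nu_j}^2\Big(\kappa-\frac\sigma{\nu_j}\Big)V_j^\circ=(w_jw_j^\top)^\circ-V_j^\circ\preceq0 .$$
Thus (11) holds.

By (10), $\gamma(A_j)\succeq\kappa\phi(A_j)$. Since $I-v_jv_j^\top\succeq0$, Lemma 7 gives
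$$\operatorname{tr}\big[\gamma(A_j)(I-v_jv_j^\top)\big]\ge\kappa\operatorname{tr}\big[\phi(A_j)(I-v_jv_j^\top)\big]\ge|v_j|^2 .$$
Summing over $j$ and using (14) proves (15), and hence (2).

**Step 4: optimality of $\alpha_0$.** The obstruction is the one found in [4]. The one-sample $t$-statistic satisfies (A) and (B) with $\nu=n-1$, as checked in the proof of Theorem 2 below. Its rejection region is
$$\Big(\sum_i\varepsilon_i\Big)^2>\rho_n\sum_i\varepsilon_i^2,\qquad \rho_n=\frac n{1+y(n-1)} .$$
By (9), $\rho_n=z^2\{1+(3-z^2)/(2n)+O(n^{-2})\}$. If $\alpha>\alpha_0$, then $z^2<3$, so there are $2\le m<n$ with $\rho_n<\rho_m<m$.

Take $m$ independent standard normal errors and $n-m$ zeros. The threshold $\rho_m$ gives rejection probability exactly $\alpha$. The smaller threshold $\rho_n$ therefore gives more than $\alpha$. $\blacksquare$

## 6. Proofs of Theorems 2 and 3

**Proof of Theorem 2.** Take
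$$w_j=\frac{c_j}{n_j}\mathbf 1,\qquad V_j=\frac{c_j^2}{n_j(n_j-1)}\Big(I-\frac{\mathbf 1\mathbf 1^\top}{n_j}\Big).$$
Then $\varepsilon_j^\top V_j\varepsilon_j=c_j^2S_j^2/n_j$. Also $V_j^\circ=(c_j/n_j)^2I=(w_jw_j^\top)^\circ$ and $V_j\preceq\frac{n_j}{n_j-1}V_j^\circ$. So (2) applies with $\nu_j=n_j-1$.

Now let sample $j$ be i.i.d. normal and let all other errors vanish. The interval becomes Student's interval for that sample. Its coverage is exactly $1-\alpha$, and is smaller if $t_{n_j-1}$ is decreased.

Finally, $t_\nu^{-2}=y(\nu)/\nu$ is increasing, by Lemma 4 and $y(0+)=0$. So using $\min_jn_j-1$ degrees of freedom for every sample only enlarges the interval. Equality is still attained when only a smallest sample has nonzero errors. $\blacksquare$

**Proof of Theorem 3.** Let $s_g=w_g^\top\varepsilon_g$. The vector $s\in\mathbb R^G$ follows the unclustered error model, and $c^\top(\hat\beta-\beta)=\mathbf 1^\top s$. The vector with entries $w_g^\top\hat e_g$ equals $s-\tilde X(\hat\beta-\beta)$. Hence
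$$\mathrm{se}^2\ge\min_{b\in\mathbb R^p}|s-\tilde Xb|^2=s^\top(I-\tilde H)s .$$
Put $V=(I-\tilde H)/(1-h)$. Then $V^\circ\succeq I=(\mathbf 1\mathbf 1^\top)^\circ$, which is (A). Also
$$V\preceq\frac I{1-h}\preceq\frac{V^\circ}{1-h},$$
which is (B) with $\nu=1/h-1$. Applying (1) to $s$ gives (3).

For equality, take the location model with $n=1/h$ i.i.d. normal observations. Its score leverage is $1/n$, and $\mathrm{se}^2/(1-h)=S^2/n$. $\blacksquare$

## 7. Complements

### Ordinary leverage does not control size

**Proposition 8.** *There is a sequence of unclustered designs with two regressors and maximal ordinary leverage tending to zero, such that for every critical value $t>1$ the robust $t$-test has*
$$\liminf\ \text{size}\ \ge\ \frac1\pi\arcsin\frac1t .$$
*This holds for each of HC0–HC4.*

At $t=1.96$ the lower bound is $17\%$. To bring it down to 5% requires $t\ge6.39$. So no valid critical value that depends only on maximal ordinary leverage can approach $1.96$.

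*Proof.* For a positive integer $m$, let $X$ have columns
$$a=(0,\ 1,\ m^{-1}\mathbf 1_{m^3},\ \mathbf 0_m),\qquad b=(1,\ 1,\ -m^{-2}\mathbf 1_{m^3},\ \mathbf 1_m).$$
They are orthogonal, with $|a|^2=m+1$ and $|b|^2=m+2+1/m$. Every ordinary leverage is therefore at most $2/m$. The HC0 statistic for the first coefficient is
$$T=\frac{a^\top\varepsilon}{(\sum_ia_i^2\hat e_i^2)^{1/2}}.$$

Let $s=\sqrt{1-t^{-2}}$. Take $\varepsilon_1=s|b|^2Z_1$, $\varepsilon_2=Z_2$, and all other errors zero. Then $a^\top\varepsilon=Z_2$ and $\hat e_2\to Z_2-sZ_1$ as $m\to\infty$. Each of the next $m^3$ residuals is $O(m^{-2})$, so together they contribute $O(m^{-3})$ to $\sum_ia_i^2\hat e_i^2$.

Hence $|T|\to|1-sZ_1/Z_2|^{-1}$ almost surely. Since $Z_1/Z_2$ is Cauchy,
$$P(|T|>t)\to\frac1\pi\Big[\arctan\frac{1+1/t}s-\arctan\frac{1-1/t}s\Big]=\frac1\pi\arcsin\frac1t .$$
The estimators HC1–HC4 multiply the squared residuals by factors that tend uniformly to 1, so they give the same limit. $\blacksquare$

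### An explicit critical value whenever one exists

Theorem 1 applies to any nonnegative quadratic variance estimator, including the case $h=1$. The next corollary makes the existence result of [13] explicit and allows clusters.

**Corollary 9.** *Let $V\succeq0$, $w\neq0$, $G\ge2$ and $\alpha\le\alpha_0$. The test that rejects when $|w^\top\varepsilon|>t\sqrt{\varepsilon^\top V\varepsilon}$ has level $\alpha$ for some finite $t$ if and only if $w_g\in\operatorname{range}V_{gg}$ for every cluster $g$. In that case one may take*
$$t=t_\nu\,\max_g\big(w_g^\top V_{gg}^{+}w_g\big)^{1/2},$$
*where $V_{gg}^+$ is the pseudoinverse and $\nu$ is any number satisfying (B). The value $\nu=1/(G-1)$ always satisfies (B).*

*Proof.* Suppose the range condition fails. Then some vector $f$ supported on one cluster has $f^\top Vf=0$ and $w^\top f\ne0$. With $\varepsilon=Z_1f$, the test rejects almost surely for every $t$.

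Suppose it holds, and let $b=\max_gw_g^\top V_{gg}^+w_g$. By Cauchy–Schwarz, $w_gw_g^\top\preceq bV_{gg}$, so Theorem 1 applies to $(w,bV)$. Cauchy–Schwarz also gives $V\preceq G\,V^\circ$. $\blacksquare$

### Correlation between clusters

**Corollary 10.** *Let $\varepsilon\sim N(0,\Gamma)$, where $\Sigma\preceq\Gamma\preceq K\Sigma$ for some positive definite $\Sigma=\Sigma^\circ$. Then (1), (2) and (3) remain true if every critical value is multiplied by $\sqrt K$. This factor is best possible.*

For unclustered data one may take $K$ to be the condition number of the correlation matrix.

*Proof.* Let $B=\bigoplus_jt_{\nu_j}^2V_j$ and $w=(w_1,\dots,w_k)$. Put $J=ww^\top-B$ and $J_K=ww^\top-KB$. Since $K\ge1$, we have both $J_K\preceq J$ and $J_K\preceq KJ$. Also $\Sigma^{-1}/K\preceq\Gamma^{-1}\preceq\Sigma^{-1}$.

Use $J_K\preceq J$ when $x^\top Jx\ge0$, and $J_K\preceq KJ$ otherwise. In both cases
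$$\frac{x^\top J_Kx}{x^\top\Gamma^{-1}x}\le K\,\frac{x^\top Jx}{x^\top\Sigma^{-1}x}\qquad(x\ne0).$$
By the min–max principle, each ordered eigenvalue of $\Gamma^{1/2}J_K\Gamma^{1/2}$ is at most $K$ times the corresponding eigenvalue of $\Sigma^{1/2}J\Sigma^{1/2}$. Therefore
$$P(\varepsilon^\top J_K\varepsilon>0)\le P(Z^\top\Sigma^{1/2}J\Sigma^{1/2}Z>0)\le\alpha .$$
The same argument applies to (3), whose rejection region also has the form $(w^\top\varepsilon)^2>\varepsilon^\top B\varepsilon$ with $B\succeq0$.

For sharpness take $\Gamma=I+(K-1)\mathbf 1\mathbf 1^\top/n$. The one-sample $t$-statistic is then exactly $\sqrt K$ times a Student variable with $n-1$ degrees of freedom. $\blacksquare$

### Scope

Some assumption on the shape of the errors is necessary. For two independent observations uniform on $[-1,1]$, Zholud's constant is $K_g=\pi/2>1$ [16, Table 1]. So the Student bound fails at small levels for that law.

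The results concern scalar contrasts. They give joint tests through Bonferroni's inequality, but no sharp bound for Wald statistics with several restrictions is claimed. For a particular design, the critical value in (3) may exceed the smallest valid one.
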